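\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{qn}[theorem]{Question}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Subquadratic Divergence and Acylindrically Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute the divergence of two families of doubles $A*_KA$ and answer a question of Olshanskii, Osin and Sapir: there are finitely presented groups whose divergence lies strictly between linear and quadratic. For a nondecreasing, subadditive, sublinear function $f\geq 1$, we show that $nf(n)$ is the divergence of\\
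1) a finitely generated group, always,\\
2) a finitely generated acylindrically hyperbolic group, if and only if $f$ grows at least as fast as $\log\log n$,\\
3) a finitely presented acylindrically hyperbolic group, if in addition $f$ is computable.

In particular $n\log\log n$, $n\log n$ and $n^\alpha$, for every computable $\alpha\in(1,2)$, occur for finitely presented groups. These groups are acylindrically hyperbolic, yet no geodesic space quasi-isometric to one of them contains a strongly contracting ray.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

In this paper, we study the divergence function $\Div_G$ of a finitely generated group $G$ in the range between linear and quadratic. Divergence measures the length of the detours needed to avoid a large ball (Definition \ref{divdef}). Call $f:\N\to[1,\infty)$ a {\bf gauge} if it is nondecreasing and subadditive and $f(n)/n\to 0$. The following condition on a gauge will be decisive:
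\begin{equation}\label{loglog}
\liminf_{n\to\infty}\frac{f(n)}{\log\log n}>0. \tag{$*$}
\end{equation}
Our main results are these:
\begin{enumerate}
\item[(A)] If a computable gauge $f$ satisfies \eqref{loglog}, then $nf(n)$ is the divergence of a finitely presented acylindrically hyperbolic group. Examples are $n\log\log n$, $n\log n$, and $n^\alpha$ for every computable $\alpha\in(1,2)$. See Theorem \ref{main}.
\item[(B)] No finitely generated acylindrically hyperbolic group has divergence $o(n\log\log n)$. For a gauge $f$, the function $nf(n)$ is the divergence of such a group exactly when \eqref{loglog} holds. See Theorem \ref{gap} and Corollary \ref{class}.
\item[(C)] For every gauge $f$, however slowly it grows, $nf(n)$ is the divergence of a finitely generated group. See Theorem \ref{lamp}.
\end{enumerate}
Statement (A) answers a question of Olshanskii, Osin and Sapir (Question \ref{mainqn} below).

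All our examples are doubles $G=A*_KA$. The simplest is the double of the integral Heisenberg group along a generator:
$$G_0=\langle\, t,v,\bar v \mid [[v,t],t],\ [[v,t],v],\ [[\bar v,t],t],\ [[\bar v,t],\bar v]\,\rangle .$$
It has the following features:
\begin{enumerate}
\item $G_0\cong(\Z^2*\Z^2)\rtimes\Z$ (Section \ref{explicit}).
\item $G_0$ is acylindrically hyperbolic (Proposition \ref{ah}).
\item The divergence of $G_0$ is $n^{3/2}$ (Theorem \ref{divthm}).
\item No geodesic space quasi-isometric to $G_0$ contains a strongly contracting ray or line (Corollary \ref{nocontr}).
\end{enumerate}

The idea comes from work of Das and Mj \cite{dm}. They double a free group along an infinitely generated subgroup with two competing properties. The subgroup is malnormal, and the double has Morse geodesics. It also has full limit set, and this creates enough detours near infinity to collapse the Floyd boundary. Thus the edge group can be chosen so that detours are plentiful but never of linear length. We use the same device and adjust the length of the detours. For (A), the subgroup $K$ is weakly malnormal, but any two of its cosets are sublinearly close. For (C), it is infinitely generated as in \cite{dm}, and is prescribed one scale at a time.

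The proofs also draw on:
\begin{enumerate}
\item Acylindrical actions on hyperbolic spaces and trees \cite{osin,mo}.
\item Olshanskii's description of the length functions of subgroups \cite{ol97,ol99}. This is not needed for $n^{3/2}$, $n\log n$ or $n\log\log n$.
\end{enumerate}

\subsection{History of the Problem}
Divergence was introduced as a quasi-isometry invariant by Gromov \cite{gromov} and Gersten \cite{gersten}, and Gersten found CAT(0) groups with quadratic divergence. Macura \cite{macura} and Behrstock and Dru\c{t}u \cite{bd} realized $n^d$ for all integers $d\geq 2$. Gruber and Sisto \cite{gs} obtained many exotic divergence functions from infinitely presented small cancellation groups.

The range below $n^2$ behaves differently. Kapovich and Leeb \cite{kl} showed that a periodic geodesic in a proper CAT(0) space has divergence either linear or at least quadratic. Olshanskii, Osin and Sapir \cite{oos} constructed groups whose divergence is nonlinear but arbitrarily close to linear. Their groups are infinitely presented, and the divergence is linear along a subsequence. They asked:

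\begin{qn}\label{mainqn}\cite[Section 7]{oos}
Is there a finitely presented group whose divergence is strictly between linear and quadratic?
\end{qn}

The closest earlier work known to us is that of Brady and Tran \cite{bt}. They constructed finitely presented groups with divergence $n^\alpha$ for a dense set of $\alpha\in[2,\infty)$, and with divergence $n^d\log n$ for integers $d\geq2$. The use of a distorted cyclic subgroup to shorten detours is due to them. Together with their theorem, (A) shows that the divergence exponents of finitely presented groups are dense in $[1,\infty)$.

By a theorem of Sisto \cite{sisto}, a finitely generated acylindrically hyperbolic group has Morse elements, and hence superlinear divergence. Statement (B) gives the optimal rate.

Our examples also settle a second question. A group which is not virtually cyclic, and which acts properly on a geodesic space with a strongly contracting element, is acylindrically hyperbolic \cite{bbf,osin}.

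\begin{qn}\label{qn2}
Does every finitely generated acylindrically hyperbolic group act properly and coboundedly on some geodesic space with a strongly contracting element?
\end{qn}

It was known that particular Morse elements can fail to be strongly contracting, and that this can depend on the generating set \cite{acgh,bt,rv}. Corollary \ref{nocontr} rules out all elements and all spaces at once, so the answer is negative.

\subsection{Notation}
\begin{enumerate}
\item $\N=\{1,2,\dots\}$ and $[x,y]=x^{-1}y^{-1}xy$.
\item $\Gamma$ is the Cayley graph of $G$ for a finite generating set, with edges from $x$ to $xs$. Paths in $\Gamma$ are edge paths.
\item $d$ is the word metric and $|x|=d(1,x)$. We write $|x|_B$ for word length in another group $B$.
\item $F\preceq F'$ means that $F(n)\leq CF'(Cn)+Cn$ for some $C\in\N$ and all $n$. We write $F\simeq F'$ if $F\preceq F'\preceq F$. Divergence is computed up to $\simeq$.
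\item A gauge $f$ is {\bf computable} if some algorithm, given $n$, returns a rational number within $1$ of $f(n)$. Every gauge satisfies $f(kn)\leq kf(n)$ for $k\in\N$.
\end{enumerate}

\section{Preliminaries}\label{prelim}

\subsection{Divergence}

\begin{defn}\label{divdef}\cite{dms}
Let $a,b,c\in G$ and $r=d(c,\{a,b\})$. Let $\dv(a,b,c)$ be the least length of a path from $a$ to $b$ that avoids the open ball of radius $r/2-2$ about $c$, or $\infty$ if there is no such path. The {\bf divergence} of $G$ is
$$\Div_G(n)=\sup\{\dv(a,b,c): a,b,c\in G,\ d(a,b)\leq n\}.$$
\end{defn}

For one-ended groups this function is finite. Its $\simeq$ class is a quasi-isometry invariant and agrees with Gersten's divergence \cite[Section 3]{dms}. By translation we may always take $c=1$. Both of our upper bounds begin with the following observations.

\begin{lemma}\label{easy}
Let $d(a,b)\leq n$ and $r=\min\{|a|,|b|\}$.
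\begin{enumerate}
\item If $r\geq n$, then $\dv(a,b,1)\leq n$. If $r<n$, then every vertex $w$ of a geodesic from $a$ to $b$ has $|w|<2n$.
\item Let $h:G\to\Z$ be a homomorphism with $|h(x)|\leq|x|$ for all $x$, and let $t$ be a generator with $h(t)=1$. Choose $\epsilon=\pm1$ with $\epsilon h(a)\geq0$. Then $|at^{\epsilon m}|\geq r/2$ for all $m\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex $w$ of a geodesic from $a$ to $b$ satisfies $r-n/2\leq|w|\leq r+n$, which gives (1). For (2), we have $|at^{\epsilon m}|\geq r-m$ and $|at^{\epsilon m}|\geq|h(at^{\epsilon m})|\geq m$.
\end{proof}

\subsection{Acylindrical Hyperbolicity}

\begin{defn}\cite{osin}
An isometric action of $G$ on a metric space $X$ is {\bf acylindrical} if for every $\rho>0$ there are $R,M$ with the following property: whenever $d_X(p,q)\geq R$, at most $M$ elements of $G$ move both $p$ and $q$ by at most $\rho$. The group $G$ is {\bf acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a geodesic hyperbolic space.
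\end{defn}

Such an action has a loxodromic element $g$, that is, one for which $i\mapsto g^io$ is a quasi-isometric embedding $\Z\to X$ \cite[Theorem 1.1]{osin}.

\begin{theorem}\label{mothm}\cite[Corollary 2.2]{mo}
Let $G=A*_KA'$ with $A\neq K\neq A'$. Suppose that $K$ is weakly malnormal, i.e.\ $K\cap xKx^{-1}$ is finite for some $x\in G$. Then $G$ is virtually cyclic or acylindrically hyperbolic.
\end{theorem}

\subsection{Length Functions}
We need the following two theorems of Olshanskii only for the group $\Z$. Both are restated in the introduction of \cite{os}.

\begin{theorem}\label{olthm}\cite{ol97,ol99}
Let $\ell:\Z\to\N\cup\{0\}$ satisfy:
\begin{enumerate}
\item $\ell(m)=\ell(-m)$, and $\ell(m)=0$ if and only if $m=0$.
\item $\ell(m+m')\leq\ell(m)+\ell(m')$.
\item There is $c$ such that $\#\{m:\ell(m)\leq r\}\leq c^r$ for all $r\in\N$.
\end{enumerate}
Then there are a finitely generated group $B$, an element $z\in B$ and $C\geq1$ with $\ell(m)/C\leq|z^m|_B\leq C\ell(m)$ for all $m$. If $\ell$ is computable, then $B$ can be chosen finitely presented.
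\end{theorem}

\section{The Main Example}\label{eg}

We first record two facts about arbitrary doubles. We then specialize to cyclic edge groups and construct the vertex group.

\subsection{Doubling}\label{doubling}
Let $A$ be a group with a finite generating set $S$, and let $K$ be a proper subgroup. Let $x\mapsto\bar x$ be an isomorphism from $A$ to a second copy $\bar A$. The {\bf double} is
$$G=A*_K\bar A=\langle A,\bar A\mid k=\bar k \text{ for } k\in K\rangle,$$
with generating set $S\cup\bar S$. Let $\Pi:G\to A$ be the retraction sending $\bar x$ to $x$. The next lemma is used in \cite{dm} for free groups.

\begin{lemma}\label{ret}
For $x\in G$ we have $|\Pi(x)|_A\leq|x|$. For $x\in A$ we have $|x|=|\bar x|=|x|_A$.
\end{lemma}

\begin{proof}
The map $\Pi$ and the two inclusions send generators to generators.
\end{proof}

Fix $v\in S\setminus K$, and for $i\in\Z$ put
$$x_{2i}=(v\bar v)^i,\qquad x_{2i+1}=(v\bar v)^iv.$$
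As in \cite{gersten,macura}, lower bounds will come from following a detour across a sequence of edge spaces.

\begin{lemma}\label{cross}
\begin{enumerate}
\item $d(x_iK,x_jK)=d(x_i,x_j)=|i-j|$.
\item Let $n\geq16$, and let $\sigma$ be a path from $x_{-n}$ to $x_n$ avoiding the open ball of radius $n/2-2$ about $1$. Then $\sigma$ passes in order through vertices $y_i=x_ik_i$, $0\leq i\leq n$, where $k_i\in K$, $k_n=1$, and $|k_i|\geq n/8$ for $i\leq n/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Bass--Serre tree has edges $xK$ and vertices $xA$, $x\bar A$. The edges $e_i=x_iK$ and $e_{i+1}$ are distinct and share a vertex, whose type alternates with $i$. So the $e_i$ are the consecutive edges of a line. If $x,x'$ are adjacent in $\Gamma$, then the edges $xK,x'K$ share a vertex. Hence the map taking $x$ to the midpoint of $xK$ is $1$-Lipschitz. Since $d(x_i,x_{i+1})=1$, this proves (1).

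As $x$ runs over an initial segment of $\sigma$, the edges $xK$ form a subtree containing $e_{-n}$. If it contains $e_{i+1}$, with $i\geq -n$, then it contains $e_i$. So we may take $y_i$ to be the first vertex of $\sigma$ in $x_iK$ for $i<n$, and $y_n$ to be the last vertex of $\sigma$. For $0\leq i\leq n/4$ we get $|k_i|\geq|y_i|-i\geq n/4-2\geq n/8$.
\end{proof}

\subsection{The Choice of $K$}\label{choice}
Until the end of Section \ref{divsec} we assume that $S$ contains elements $t,v$ such that:
\begin{enumerate}
\item[(i)] There is a homomorphism $h:A\to\Z$ with $h(t)=1$ and $h(s)=0$ for all $s\in S\setminus\{t\}$.
\item[(ii)] $v$ commutes with no nontrivial power of $t$.
\end{enumerate}
We take $K=\langle t\rangle$, and extend $h$ to $G$ by composing with $\Pi$. Then $|h(x)|\leq|x|$ for all $x\in G$.

\begin{prop}\label{ah}
$G$ is acylindrically hyperbolic. It is finitely presented if $A$ is.
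\end{prop}

\begin{proof}
If $vt^mv^{-1}=t^{m'}$, then $m=m'$ by (i), and $m=0$ by (ii). So $K\cap vKv^{-1}=\{1\}$. Two infinite subgroups of a virtually cyclic group intersect nontrivially, so $G$ is not virtually cyclic, and Theorem \ref{mothm} applies. The second claim holds because $K$ is cyclic.
\end{proof}

The distance between $xt^m$ and $xst^m$ is $|t^{-m}st^m|$. These numbers measure how fast neighboring cosets of $K$ move apart. Put
$$D(R)=\max\{|t^{-m}st^m|_A: s\in S,\ m=\pm R\}.$$

\begin{defn}\label{spread}
Let $f$ be a gauge. We say that $K$ has {\bf spread} $f$ if there is $C\geq1$ such that
$$D(2^j)\leq Cf(2^j)\ \text{ for all } j\geq0,\qquad |t^{-m}vt^m|_A\geq f(|m|)/C\ \text{ for all } m\neq0.$$
\end{defn}

The upper bound is required only at powers of $2$. The elements $t^{-m}vt^m$ are distinct, so an upper bound at every $m$ would force $f$ to grow at least logarithmically.

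\subsection{The Construction of $A$}\label{constrn}
Let $B$ be a group with a finite generating set $S_B$, and let $z\in B$ have infinite order. Define
$$A(B,z)=(B*\langle v\rangle)\times\langle u\rangle,\qquad t=zu,\qquad S=S_B\cup\{v,t\},$$
where $\langle u\rangle$ and $\langle v\rangle$ are infinite cyclic. Let $h$ be the exponent of $u$. Then (i) and (ii) hold.

For $s\in S_B\cup\{v\}$ we have $t^{-m}st^m=z^{-m}sz^m$. In the generators $S_B\cup\{v,u\}$ this element has length at most $2|z^m|_B+1$, with equality if $s=v$. Passing to $S$ changes lengths by a bounded factor. Hence $K$ has spread $f$ provided that, for some $C$,
\begin{equation}\label{Bcond}
|z^{2^j}|_B\leq Cf(2^j)\ \text{ for all } j\geq0,\qquad |z^m|_B\geq f(m)/C\ \text{ for all } m\geq1.
\end{equation}

\begin{prop}\label{exist}
If a gauge $f$ satisfies \eqref{loglog}, then there is a pair $(B,z)$ satisfying \eqref{Bcond}. If $f$ is computable, then $B$ can be chosen finitely presented.
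\end{prop}

\begin{proof}
Choose integers $w_j$ with $f(2^j)\leq w_j\leq f(2^j)+3$. If $f$ is computable, choose them computably. Define
$$\ell(m)=\min\Big\{\sum_{k=1}^pw_{j_k}\ :\ p\geq0,\ m=\sum_{k=1}^p\pm2^{j_k}\Big\}.$$
Conditions (1) and (2) of Theorem \ref{olthm} hold. We have $\ell(2^j)\leq w_j\leq4f(2^j)$. As $f$ is nondecreasing and subadditive, we also have $\ell(m)\geq f(m)$ for $m\geq1$.

We check condition (3). Since $f\geq1$ satisfies \eqref{loglog}, there is $\beta>0$ with $\beta w_j\geq4\log(j+2)$ for all $j\geq0$. Hence $\sum_j2e^{-\beta w_j}\leq2\sum_{k\geq2}k^{-4}<1/2$. Summing over all signed sequences $(\pm2^{j_1},\dots,\pm2^{j_p})$ gives
$$\sum_{m\in\Z}e^{-\beta\ell(m)}\leq\sum_{p\geq0}2^{-p}=2.$$
So $\#\{m:\ell(m)\leq r\}\leq2e^{\beta r}$.

Finally, suppose that $f$ is computable. Given $m$, search for $J$ with $w_J>|m|w_0+3$. For $j\geq J$ we have $w_j\geq w_J-3>|m|w_0\geq\ell(m)$. So the minimum defining $\ell(m)$ is attained with all $j_k<J$ and $p\leq|m|w_0$, and $\ell$ is computable. Now apply Theorem \ref{olthm}.
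\end{proof}

\subsection{Three Explicit Cases}\label{explicit}
The following examples do not depend on Theorem \ref{olthm}.

\smallskip
\noindent{\bf Spread $\sqrt n$.} Let $A$ be the Heisenberg group, generated by $S=\{t,v\}$ with $z=[v,t]$ central. Then $t^{-m}vt^m=vz^m$, and $|z^m|_A$ is well known to be comparable to $\sqrt{|m|}$. The double is the group $G_0$ of the Introduction. Since $A=\langle v,z\rangle\rtimes\langle t\rangle$, we have $G_0\cong(\Z^2*\Z^2)\rtimes\Z$.

\smallskip
\noindent{\bf Spread $\log n$.} Let $B_1=\langle z,s_1\mid s_1^{-1}zs_1=z^2\rangle$. Then $z^{2^j}=s_1^{-j}zs_1^j$ has length at most $2j+1$. Conversely, suppose that a word of length $n$ represents $z^m$. By Britton's lemma, the letters $s_1^{\pm1}$ can be removed two at a time, and each removal at most doubles the length. So $|m|\leq n2^n\leq4^n$. Thus \eqref{Bcond} holds for $f_1(n)=\log_2(1+n)$.

\smallskip
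\noindent{\bf Spread $\log\log n$.} Let $B_2=\langle B_1,s_2\mid s_2^{-1}s_1s_2=s_1^2\rangle$. The binary expansion of $j$ gives $|s_1^j|_{B_2}=O(\log(j+2))$, and hence $|z^{2^j}|_{B_2}=O(\log(j+2))$. Conversely, suppose that a word of length $n$ represents $z^m$. Any word in $z,s_1$ representing $s_1^k$ has length at least $|k|$, so removing two letters $s_2^{\pm1}$ by Britton's lemma again at most doubles the length. Therefore $|z^m|_{B_1}\leq4^n$ and $|m|\leq4^{4^n}$. Thus \eqref{Bcond} holds for $f_2(n)=\log_2(1+f_1(n))$.

\section{Divergence of $G$}\label{divsec}

The goal of this section is the following computation.

\begin{theorem}\label{divthm}
If $K$ has spread $f$, then $\Div_G(n)\simeq nf(n)$.
\end{theorem}

\subsection{The Upper Bound}

\begin{prop}\label{upper}
If $n,R\in\N$ and $R\geq3n+D(R)$, then $\Div_G(n)\leq4R+6nD(R)$.
\end{prop}

\begin{proof}
Let $d(a,b)\leq n$ and $r=\min\{|a|,|b|\}$. By Lemma \ref{easy}(1) we may assume that $r<n$ and $|a|,|b|<2n$.

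Let $m=\pm R$, and let $x\in G$ with $|x|\leq2n$. Take a geodesic $1=w_0,w_1,\dots,w_k=x$. Since $t=\bar t$, consecutive points $w_it^m$ are at distance at most $D(R)$. Joining them by geodesics gives a path $P(x,m)$ from $t^m$ to $xt^m$, of length at most $|x|D(R)$. Every vertex $y$ of this path satisfies
$$|y|\geq|h(y)|\geq R-2n-D(R)\geq n.$$

Choose $\epsilon=\pm1$ with $\epsilon h(a)\geq0$. We join $a$ to $x_n$ in four stages:
\begin{enumerate}
\item from $a$ to $at^{\epsilon R}$ along $aK$,
\item from $at^{\epsilon R}$ to $t^{\epsilon R}$ along the reverse of $P(a,\epsilon R)$,
\item from $t^{\epsilon R}$ to $x_nt^{\epsilon R}$ along $P(x_n,\epsilon R)$,
\item from $x_nt^{\epsilon R}$ to $x_n$ along $x_nK$.
\end{enumerate}
The first stage stays at distance at least $r/2$ from $1$, by Lemma \ref{easy}(2). The others stay at distance at least $n$, the last by Lemma \ref{cross}(1). The total length is at most $2R+3nD(R)$. Join $b$ to $x_n$ in the same way, and concatenate the two paths.
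\end{proof}

\subsection{The Lower Bound}

\begin{prop}\label{lower}
For $n\geq16$,
$$\Div_G(2n)\geq\frac n8\,\min_{|m|\geq n/8}|t^{-m}vt^m|_A.$$
\end{prop}

\begin{proof}
By Lemma \ref{cross}(1), it suffices to bound the length of a path $\sigma$ as in Lemma \ref{cross}(2). Write $k_i=t^{m_i}$, so that $|m_i|\geq n/8$ for $0\leq i\leq n/4$. By Lemma \ref{ret},
$$d(y_i,y_{i+1})=|t^{-m_i}vt^{m_{i+1}}|_A.$$
Applying $h$ shows that this is at least $|m_{i+1}-m_i|$. By the triangle inequality it is also at least $|t^{-m_i}vt^{m_i}|_A-|m_{i+1}-m_i|$. Averaging the two bounds gives
$$d(y_i,y_{i+1})\geq\tfrac12|t^{-m_i}vt^{m_i}|_A.$$
Now sum over the integers $i\in[0,n/4]$, of which there are at least $n/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{divthm}]
Let $C$ be as in Definition \ref{spread}. Given $n$, let $R$ be the power of $2$ with $4n\leq R<8n$. Then $D(R)\leq8Cf(n)$, which is at most $n$ for large $n$. Proposition \ref{upper} then gives $\Div_G(n)\leq32n+48Cnf(n)$. Small values of $n$ are covered because $\Div_G$ is nondecreasing.

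If $|m|\geq n/8$, then $f(|m|)\geq f(n)/8$. So Proposition \ref{lower} gives $\Div_G(2n)\geq nf(n)/(64C)$ for $n\geq16$.
\end{proof}

We can now answer Question \ref{mainqn}.

\begin{theorem}\label{main}
Let $f$ be a gauge satisfying \eqref{loglog}. Then there is a finitely generated acylindrically hyperbolic group $G$ with $\Div_G(n)\simeq nf(n)$. If $f$ is computable, then $G$ can be chosen finitely presented.

In particular, there are finitely presented groups with divergence $n\log\log n$, $n\log n$, and $n^\alpha$ for every computable real $\alpha\in(1,2)$.
\end{theorem}

\begin{proof}
Take $(B,z)$ from Proposition \ref{exist}, and let $G$ be the double of $A(B,z)$ along $\langle t\rangle$. Apply Proposition \ref{ah} and Theorem \ref{divthm}. For the last sentence use the gauges $f_2$, $f_1$ and $n^{\alpha-1}$.
\end{proof}

\section{The Gap for Acylindrically Hyperbolic Groups}\label{gapsec}

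In this section $G$ is an arbitrary finitely generated acylindrically hyperbolic group. We prove:

\begin{theorem}\label{gap}
There is $C>0$ such that for every $\lambda\geq1$,
$$\#\{j\in\N:\Div_G(2^j)\leq\lambda2^j\}\leq e^{C\lambda}.$$
In particular, $\limsup_{n\to\infty}\Div_G(n)/(n\log\log n)>0$.
\end{theorem}

The proof is a counting argument. A short detour around a loxodromic axis contains a short subword that makes definite progress along the axis. By acylindricity, a given word can do this from only a few positions, so different scales need many different words.

Fix an acylindrical action of $G$ on a geodesic hyperbolic space $X$, a point $o\in X$ and a loxodromic element $g$. For $x\in G$, let $\pi(x)$ be the least integer $i$ minimizing $d_X(xo,g^io)$. Then $\pi(1)=0$ and $\pi(g^kx)=\pi(x)+k$. By the standard properties of closest point projection to a quasigeodesic in a hyperbolic space, there is $E\in\N$ such that:
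\begin{enumerate}
\item[(a)] $|\pi(x)-\pi(x')|\leq E\,d(x,x')$ for all $x,x'\in G$.
\item[(b)] If $\pi(x')-\pi(x)\geq E$, then every geodesic from $xo$ to $x'o$ passes within $E$ of $g^io$, for each $i$ with $\pi(x)\leq i\leq\pi(x')$.
\end{enumerate}
Enlarge $E$ so that $|g|\leq E$ and $d_X(o,so)\leq E$ for every generator $s$. By acylindricity there are integers $L\geq E$ and $M$ such that at most $M$ elements of $G$ move both $o$ and $g^Lo$ by at most $2E+2$. For $y\in G$ and $\rho\geq1$ put
$$\XX(y)=\{x\in G:\pi(x)=0,\ \pi(xy)\geq L\},\qquad \XX_\rho=\bigcup_{|y|\leq\rho}\XX(y).$$
The next lemma is a quantitative form of the finiteness axiom for projections in \cite{bbf}.

\begin{lemma}\label{count}
There is $C_1$ such that $\#\XX_\rho\leq e^{C_1\rho}$ for all $\rho\geq1$.
\end{lemma}

\begin{proof}
Fix $y$ and a unit speed geodesic $\gamma$ from $o$ to $yo$. Its length is at most $E|y|$. If $x\in\XX(y)$, then by (b) there are integers $p,q\in[0,E|y|]$ with
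$$d_X(x\gamma(p),o)\leq E+1,\qquad d_X(x\gamma(q),g^Lo)\leq E+1.$$
If $x$ and $x'$ give the same pair $(p,q)$, then $x'x^{-1}$ moves both $o$ and $g^Lo$ by at most $2E+2$. Hence $\#\XX(y)\leq M(E|y|+1)^2$. The lemma follows because balls in $G$ grow at most exponentially.
\end{proof}

Put $N_0=8E^2(L+E)$, and note that $N_0\geq16E$.

\begin{lemma}\label{scale}
Let $n\geq N_0$ and $\mu\geq1$. If $\dv(g^{-n},g^n,1)\leq\mu n$, then some $x\in\XX_{2N_0\mu}$ satisfies
$$\frac n{4E}\leq|x|\leq(\mu+E+1)n.$$
\end{lemma}

\begin{proof}
By (a), $|g^{\pm n}|\geq n/E$. So there is a path $\sigma$ from $g^{-n}$ to $g^n$, of length at most $\mu n$, all of whose vertices $w$ satisfy
\begin{equation}\label{annulus}
\frac{3n}{8E}\leq\frac n{2E}-2\leq|w|\leq(\mu+E)n.
\end{equation}
Let $q=\lfloor n/N_0\rfloor$, so that $q\geq n/(2N_0)$. Along $\sigma$ the function $\pi$ goes from $-n$ to $n$ in steps of size at most $E$. For $0\leq k\leq q$, let $w_k$ be the first vertex of $\sigma$ with $\pi(w_k)\geq k(L+E)$. These vertices occur in order, and $\pi(w_k)<k(L+E)+E$. In particular $\pi(w_{k+1})-\pi(w_k)\geq L$.

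For some $k<q$ we have $d(w_k,w_{k+1})\leq\mu n/q\leq2N_0\mu$. Put $x=g^{-\pi(w_k)}w_k$ and $y=w_k^{-1}w_{k+1}$. Then $\pi(x)=0$ and $\pi(xy)\geq L$, so $x\in\XX_{2N_0\mu}$. Moreover
$$|g^{\pi(w_k)}|\leq Eq(L+E)\leq\frac n{8E}.$$
The bounds on $|x|$ now follow from \eqref{annulus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Fix $k\in\N$ with $2^k\geq2E$, and put $\mu=2^k\lambda$. Suppose that $\Div_G(2^j)\leq\lambda2^j$ and that $n=2^{j-k}\geq N_0$. As $d(g^{-n},g^n)\leq2En\leq2^j$, Lemma \ref{scale} applies and gives an element $x\in\XX_{2N_0\mu}$. The length of $x$ determines $n$ up to a factor of $4E(\mu+E+1)$. By Lemma \ref{count}, the number of such $j$ is therefore at most
$$\big(1+\log_2(4E(\mu+E+1))\big)\,e^{2C_1N_0\mu}.$$
The number of $j$ with $2^{j-k}<N_0$ does not depend on $\lambda$. This proves the first statement.

For large $N$, take $\lambda=(\log N)/(2C)$. At most $\sqrt N$ values of $j$ satisfy $\Div_G(2^j)\leq\lambda2^j$. So some $j\in[N/2,N]$ has $\Div_G(2^j)>2^j(\log j)/(2C)$, which proves the second statement.
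\end{proof}

\begin{cor}\label{class}
Let $f$ be a gauge. There is a finitely generated acylindrically hyperbolic group with divergence $nf(n)$ if and only if $f$ satisfies \eqref{loglog}.
\end{cor}

\begin{proof}
Sufficiency is Theorem \ref{main}. If $\Div_G(n)\preceq nf(n)$, then $\Div_G(n)\leq C'nf(n)$ for some $C'\geq1$. So every $j\leq N$ satisfies $\Div_G(2^j)\leq C'f(2^N)2^j$. Theorem \ref{gap} gives $\log N\leq CC'f(2^N)$. As $f$ is nondecreasing, \eqref{loglog} follows.
\end{proof}

\begin{rmk}
The $\limsup$ in Theorem \ref{gap} cannot be replaced by $\liminf$. Let $B=\langle B_1,s_2\mid s_2^{-1}zs_2=s_1\rangle$ be the Baumslag--Gersten group, in which $|z^{2^m}|_B\leq2|z^m|_B+5$. Let $T(0)=1$ and $T(k+1)=2^{T(k)}$. Then $|z^{T(k)}|_B=O(2^k)$. For the double $G$ of $A(B,z)$, Proposition \ref{upper} with $R=T(k)$ and $n=R/4$ gives $\Div_G(n)=O(2^kn)$. Along this sequence $2^k=o(\log\log n)$.
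\end{rmk}

\section{Doubling along an Infinitely Generated Subgroup}\label{lampsec}

We now show that the gap disappears without acylindrical hyperbolicity.

\begin{theorem}\label{lamp}
For every gauge $f$ there is a subgroup $K$ of the lamplighter group $A=(\Z/2)\wr\Z$ such that the double $G=A*_K\bar A$ has $\Div_G(n)\simeq nf(n)$.
\end{theorem}

\subsection{The Construction of $K$}
Let $S=\{z,t\}$, where $z$ is the lamp and $t$ is the shift, and put $z_p=t^pzt^{-p}$. For $j\geq0$ let $q_j=\lceil2^j/f(2^j)\rceil$, so that $1\leq q_j\leq2^j$. Let $\Omega$ be obtained from $\Z$ by deleting $0$ and all integers
$$\pm(2^j+kq_j)\qquad\text{with } j,k\geq0 \text{ and } kq_j<2^j.$$
Then:
\begin{enumerate}
\item[($\Omega_1$)] $\Omega$ contains every $p$ with $2^j<|p|<2^j+q_j$.
\item[($\Omega_2$)] Every run of consecutive integers in $\Omega$ lies in $\{p:2^j<|p|<2^{j+1}\}$ for some $j$, and has fewer than $2^j/f(2^j)$ elements.
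\end{enumerate}
Define $K=\langle z_p:p\in\Omega\rangle$. We use the notation of Section \ref{doubling} with $v=t$, so that $\Pi(x_i)=t^i$.

For $x\in G$ write $\Pi(x)=\big(\prod_{p\in\eta(x)}z_p\big)t^{h(x)}$. We call the finite set $\eta(x)\subset\Z$ the set of lit lamps and $h(x)$ the cursor. Along an edge of $\Gamma$, either the cursor moves by one or the lamp at the cursor is switched. Hence
\begin{equation}\label{far}
|x|\geq|h(x)|,\qquad |x|\geq|p|\ \text{ for all } p\in\eta(x).
\end{equation}

\subsection{The Lower Bound}
Let $n\geq16$, and let $\sigma$ and $y_i=x_ik_i$ be as in Lemma \ref{cross}(2). Put $\eta_i=\eta(y_i)=\eta(k_i)+i$. Then $\eta_i\subset\Omega+i$ and $\eta_n=\emptyset$.

Let $0\leq i\leq n/4$. An element of $K$ whose lit lamps lie in $[-m,m]$, with $m\geq1$, has length at most $7m$. As $|k_i|\geq n/8$, there is $p\in\eta_i$ with $|p-i|\geq n/56$. Let $i'\leq n$ be the least index after $i$ with $p\notin\eta_{i'}$. The integers $p-i,\dots,p-(i'-1)$ form a run in $\Omega$. With $j$ as in ($\Omega_2$), we get
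$$i'-i<2^j/f(2^j),\qquad |p-(i'-1)|>2^j,\qquad 2^j>n/112.$$
Between $y_{i'-1}$ and $y_{i'}$ the lamp $p$ is switched off, so the cursor travels from $i'-1$ to $p$. The part of $\sigma$ between $y_i$ and $y_{i'}$ therefore has length at least
$$2^j>(i'-i)f(2^j)\geq(i'-i)f(n)/112.$$
Start with $i=0$, and repeat with $i'$ in place of $i$ until the index exceeds $n/4$. Adding the estimates gives $\Div_G(2n)\geq nf(n)/448$.

\subsection{The Upper Bound}
Let $d(a,b)\leq n$ and $r=\min\{|a|,|b|\}$. Let $a=w_0,\dots,w_m=b$ be a geodesic. By Lemma \ref{easy}(1) we may assume that $r<n$ and that $|w_i|<2n$ for all $i$. We shall follow this geodesic while keeping a distant lamp lit.

Choose $j$ with $8n\leq2^j<16n$. Then $q_j\geq n/(2f(n))$, and we may assume that $n$ is so large that $q_j\geq4$. Put
$$p_0=2^j+\lfloor q_j/2\rfloor,\qquad \kappa=\lfloor q_j/4\rfloor\geq\frac n{16f(n)}.$$
Let $J$ be the set of integers within $\kappa$ of $p_0$ or of $-p_0$. By ($\Omega_1$) we have $J\subset\Omega$, and $8n<|p|<32n$ for $p\in J$. Call a vertex {\it safe} if it has a lit lamp outside $[-6n,6n]$. By \eqref{far}, safe vertices are at distance more than $r$ from $1$, and $w_iz_p$ is safe for all $i$ and all $p\in J$. We use three moves.

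\smallskip
\noindent{\bf Starting.} Choose $\epsilon=\pm1$ with $\epsilon h(a)\geq0$. The word $t^{\epsilon p_0}zt^{-\epsilon p_0}$ labels a path of length at most $64n$ from $a$ to $az_{\epsilon p_0}$. Before the letter $z$ it stays at distance at least $r/2$ from $1$, by Lemma \ref{easy}(2). After that letter its vertices are safe. The same applies at $b$, with its own sign.

\smallskip
\noindent{\bf Sliding.} Let $s=w_i^{-1}w_{i+1}$, and suppose that $p$ and $p'=p-h(s)$ both lie in $J$. Then $z_p=\bar z_p$ and $z_{p'}=\bar z_{p'}$. So $z_ps=sz_{p'}$ holds whichever factor contains $s$. Hence the safe vertices $w_iz_p$ and $w_{i+1}z_{p'}$ are adjacent. Beginning with $p=\pm p_0$, we can slide $\kappa$ times in succession.

\smallskip
\noindent{\bf Exchanging.} Let $p\neq p'$ lie in $J$. The word $(t^{p'}zt^{-p'})(t^pzt^{-p})$ labels a path of length at most $128n$ from $w_iz_p$ to $w_iz_{p'}$. Its vertices are safe, because the new lamp is lit before the old one is switched off.

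\smallskip
Start at $a$ and slide along the geodesic, exchanging back to $p_0$ after every $\kappa$ steps. At the end, exchange to the one of $\pm p_0$ that is used at $b$, and run the starting move at $b$ backwards. There are at most $n/\kappa+2\leq16f(n)+2$ exchanges. The total length is thus $O(nf(n))$, and the path stays at distance at least $r/2$ from $1$. This completes the proof of Theorem \ref{lamp}. $\Box$

\section{Absence of Strongly Contracting Rays}\label{contrsec}

Finally we turn to Question \ref{qn2}.

\begin{defn}
Let $Y$ be a geodesic metric space, and let $I$ be $\Z$ or $\N\cup\{0\}$. A quasi-isometric embedding $\gamma:I\to Y$ is a {\bf strongly contracting} line or ray if there is $C_0$ with the following property: whenever $d_Y(y,y')\leq d_Y(y,\gamma(I))$, every point of $\gamma(I)$ closest to $y$ is within $C_0$ of every point of $\gamma(I)$ closest to $y'$. An isometry is strongly contracting if one of its orbits is a strongly contracting line.
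\end{defn}

The next fact is well known (compare \cite{ak}). We include the argument in the form that we need.

\begin{prop}\label{quad}
If a finitely generated group $G$ is quasi-isometric to a geodesic space $Y$ containing a strongly contracting line or ray, then $n^2\preceq\Div_G(n)$.
\end{prop}

\begin{proof}
Let $\phi:G\to Y$ be a quasi-isometry. Choose $g_i\in G$ with $\phi(g_i)$ uniformly close to $\gamma(i)$. For $x\in G$ choose $\pi(x)\in I$ with $\gamma(\pi(x))$ closest to $\phi(x)$, and put $\rho(x)=d(x,g_{\pi(x)})$. There is $C\geq1$ such that:
\begin{enumerate}
\item $|i-j|/C-C\leq d(g_i,g_j)\leq C|i-j|+C$ and $|\pi(g_i)-i|\leq C$.
\item $|\pi(x)-\pi(x')|\leq C$ whenever $d(x,x')\leq1+\rho(x)/C$.
\end{enumerate}
For large $\rho(x)$, the distance from $\phi(x)$ to $\gamma(I)$ is comparable to $\rho(x)$, and (2) follows from strong contraction. For bounded $\rho(x)$, the points $\phi(x)$ and $\phi(x')$ are boundedly close to each other and to $\gamma(I)$, and (2) follows from the triangle inequality.

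Let $n$ be large and put $\epsilon=1/(12C^2)$. Let $\sigma$ be a path as in the definition of $\dv(g_0,g_{2n},g_n)$. Its vertices are at distance at least $n/(3C)$ from $g_n$. By (1), those with $|\pi(x)-n|\leq\epsilon n$ have $\rho(x)\geq\epsilon n$. By (2), $\pi$ changes by at most $C$ along an edge. So $\sigma$ has a subpath of such vertices along which $\pi$ increases by at least $2\epsilon n-2C$. Cut this subpath into pieces of length $\lceil\epsilon n/C\rceil$, the last possibly shorter. By (2), each piece changes $\pi$ by at most $C$. Hence $\sigma$ has length at least $(2\epsilon n/C-3)\epsilon n/C$. Since $d(g_0,g_{2n})\leq2Cn+C$, the result follows.
\end{proof}

\begin{cor}\label{nocontr}
Let $G$ be $G_0$ or any group given by Theorem \ref{main}. Then $G$ is acylindrically hyperbolic, but no geodesic space quasi-isometric to $G$ contains a strongly contracting line or ray. In particular, no proper cobounded action of $G$ on a geodesic space has a strongly contracting element.
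\end{cor}

\begin{proof}
The divergence of $G$ is $o(n^2)$, so Proposition \ref{quad} gives the first claim. The second follows from the \v{S}varc--Milnor lemma.
\end{proof}

\noindent{\bf Concluding Remarks:}
The groups of Section \ref{lampsec} go below $n\log\log n$, but their edge groups are infinitely generated, and we do not know how to imitate them with a finite presentation. We leave the following open.

\begin{qn}
Is there a finitely presented group whose divergence is nonlinear and $o(n\log\log n)$?
\end{qn}

By Theorem \ref{gap}, such a group cannot be acylindrically hyperbolic. By Theorem \ref{mothm}, it cannot be a nontrivial amalgam over a weakly malnormal subgroup.

\end{document}
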